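\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsfonts, amsthm, amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ra}{\rightarrow}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\diag}{diag}

\title{Untwisted geodesics and torsion homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a closed arithmetic hyperbolic $3$-manifold has one closed geodesic with trivial holonomy, then such geodesics generate a subgroup of finite index in its fundamental group. We deduce that, over an imaginary quadratic field, every non-Eisenstein mod $p$ class has a non-zero period along a torus defined by a CM field.
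\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent Let $F$ be a number field with exactly one complex place, and let $D$ be a quaternion division algebra over $F$ ramified at all real places. Torsion-free arithmetic subgroups $\Gamma$ of the norm one group $D^1$ give closed hyperbolic $3$-manifolds $X=\Gamma\backslash\mb{H}^3$. A basic problem is to decide how much of the homology of $X$ comes from special cycles in the sense of Kudla and Millson (\cite{km}). The one-dimensional special cycles are made of closed geodesics with trivial holonomy, which we call \emph{untwisted}. They correspond to the elements of $\Gamma$ with real trace. When $F$ is imaginary quadratic they are, up to multiples, the geodesics whose torus is defined by a CM field.

\medskip

\noindent For congruence groups and rational coefficients one can use automorphic forms. This is how Bergeron, Millson and Moeglin (\cite{bmm}) treat cohomology of small degree in higher dimensions. In dimension three, periods along untwisted geodesics occur in the Fourier coefficients of theta lifts to $\Sp_4$, whose non-vanishing is studied in \cite{hst} and \cite{ta}. These methods see neither non-congruence covers nor torsion, although torsion is expected to make up most of $H_1(X,\mb{Z})$ (\cite{bv}, \cite{cv}).

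\medskip

\noindent Special cycles have recently been studied integrally, through their linking numbers (\cite{ch}) and through the algebraic theta functions of Kallal and Venkatesh (see \cite{ka}). To our knowledge, the question of whether they detect torsion classes has remained open. The classical non-vanishing theorems for toric periods modulo $p$ concern modular symbols (\cite{st}) and CM points (\cite{va}), and $X$ has neither. Our main theorem answers the question already in the fundamental group.

\begin{theo}\label{theo-a}
Let $X$ be a closed orientable arithmetic hyperbolic $3$-manifold which contains an untwisted closed geodesic. Then the elements of $\pi_1(X)$ with trivial holonomy generate a subgroup of finite index.
\end{theo}

\noindent The hypothesis holds exactly when $F$ is a quadratic extension of a totally real field, so it is automatic over an imaginary quadratic field. There is no congruence assumption on $X$ and no condition on the finite ramification of $D$. If $D$ is ramified at a prime but not at its conjugate, then $X$ contains no totally geodesic surface (\cite{mr}, \S 9.5). In that case $\Gamma$ has neither unipotent elements nor non-elementary Fuchsian subgroups, so the usual ways of generating an arithmetic group (\cite{rv}, \cite{ve}) are not available.

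\medskip

\noindent The proof rests on a relation between four untwisted elements, which depends on a point of a conic. We choose this point so that its denominators avoid the primes of norm $\pm1$ modulo a large power of a prime $\ell$. This shows that a homomorphism which kills untwisted elements is virtually invariant under conjugation by a group of higher rank, and the normal subgroup theorem of Margulis applies. Three of the ideas have precedents. Words in large powers of a unit are used by McMullen (\cite{mc}) to produce geodesics with a prescribed field. Approximation in tori with denominators in a prescribed set of primes is used by Prasad and Rapinchuk for the congruence subgroup problem (\cite{pr}, see also \cite{ra}). Passing from invariance under a commensurating element to an $S$-arithmetic group goes back to the argument of Serre in \cite{th}.

\medskip

\noindent Our second result describes the homology that is missed when $\Gamma$ is a congruence group. We call a class \emph{Eisenstein} if it is killed by a power of $T_{\mf q}-\deg T_{\mf q}$ for almost all primes $\mf q$, where $T_{\mf q}$ is the Hecke operator recalled in Section \ref{sec-torsion}.

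\begin{theo}\label{theo-b}
Let $F$ be imaginary quadratic, let $\Gamma\subset D^1$ be a congruence subgroup, let $p$ be any prime, and let $c\in H^1(\Gamma,\bar{\mb{F}}_p)$ be a class which is not Eisenstein. Then there is $\gamma\in\Gamma$ with $\tr\gamma\in\mb{Z}$ and $c(\gamma)\neq0$, such that $F(\gamma)$ is the compositum of $F$ with a real quadratic field $K$. We may require that any finite set of rational primes above which $D$ is unramified splits in $K$.
\end{theo}

\noindent We obtain this from the same invariance property, applied at almost every place. Our motivation is the problem of attaching Galois representations to torsion classes for an arbitrary $D$, which Scholze solved for the matrix algebra (\cite{sch}). Theorem \ref{theo-b} gives a non-vanishing statement that a transfer through CM tori would need. We do not construct such a transfer here.

\subsection{Notations}

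We regard $F$ as a subfield of $\mb{C}$ and $D$ as a subalgebra of $M_2(\mb{C})$, and we write $\tr$ for the reduced trace. A subgroup of $D^1$ is arithmetic if it is commensurable with the norm one group $\mc{O}^1$ of an order $\mc{O}$. A non-trivial element of a torsion-free arithmetic subgroup is loxodromic. It is untwisted if and only if its trace is real, and then $(\tr\gamma)^2>4$.

\medskip

\noindent Suppose that such an element $\gamma$ exists, and put $k=F\cap\mb{R}$. Every proper subfield of $F$ is totally real. Since $D$ is definite at the real places, a real embedding of $F$ sends $\tr\gamma$ into $[-2,2]$, so it cannot extend the inclusion $k\subset\mb{R}$. Hence $[F:k]=2$. From now on we assume that $F$ is quadratic over the totally real field $k\subset\mb{R}$, with conjugation $a\mapsto\bar a$. Untwisted elements then do exist, as we shall see in Section \ref{sec-gen}.

\medskip

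\noindent For a finite place $w$ of $k$, let $q_w$ be the size of the residue field. We put $F_w=F\otimes_kk_w$, $D_w=D\otimes_kk_w$ and $G_w=D_w^1$. We write $\mc{O}_w$ for the closure of $\mc{O}$ in $D_w$, and $\mc{O}[1/v]$ for the set of elements of $D$ lying in $\mc{O}_w$ for all $w\neq v$.

\medskip

\noindent We fix a finite set $S$ of finite places of $k$ containing those below the ramified primes of $D$. For $w\in S$ we fix $\delta_w\in k_w^\times$ which is not a square in $F_{\mf p}$ for any ramified prime $\mf p\mid w$. This is possible because $k_w$ has at least four square classes, of which at most two become trivial in $F_{\mf p}$.

\begin{defi}
An element $\gamma\in D^1$ is special if $\tr\gamma\in k$, $(\tr\gamma)^2>4$, and $(\tr\gamma)^2-4\in\delta_wk_w^{\times2}$ for all $w\in S$.
\end{defi}

\noindent We use two theorems on arithmetic groups. Let $v\notin S$, so that $G_v\simeq\SL_2(F_v)$. The first is strong approximation (\cite{plr}, Theorem 7.12): $D^1$ is dense in its group of finite adelic points, and $\mc{O}[1/v]^1$ is dense both in $G_v$ and in $\SL_2(\mb{C})$. In particular, an arithmetic subgroup has open closure in $G_v$. The second is the normal subgroup theorem (\cite{ma}, Chapter VIII): if $\Lambda$ has finite index in $\mc{O}[1/v]^1$, then every infinite normal subgroup of $\Lambda$ has finite index.

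\section{Relations between geodesics}

\subsection{A trace identity}

Let $\delta\in k^\times$ and let $k'$ be a field containing $k$. Let $D^0_{k'}$ be the space of trace zero elements of $D\otimes_kk'$. It carries the bilinear form $(x,y)=\tr(xy)/2\delta$, with values in $F\otimes_kk'$. We put
$$\mc{X}(k')=\{x\in D^0_{k'}\mid x^2=\delta\}=\{x\in D^0_{k'}\mid (x,x)=1\}.$$
Each $x\in\mc{X}(k')$ defines a homomorphism from the norm one elements of $k[\sqrt\delta]$ to $(D\otimes_kk')^1$, given by
$$\lambda=\alpha+\beta\sqrt\delta\ \longmapsto\ \lambda(x)=\alpha+\beta x.$$
To a triple $x,y,z\in D^0_{k'}$ we attach the quantities
$$a=(x,y),\quad b=(y,z),\quad c=(x,z),\quad \sigma=1+a+b+c,\quad \tau=\tr(xyz)/2\delta.$$

\begin{lemm}\label{lemm-trace}
Let $x,y,z\in\mc{X}(k')$, and let $\lambda=\alpha+\beta\sqrt\delta$ have norm one. Put $\gamma=\lambda(x)\lambda(y)\lambda(z)$ and $\kappa=\alpha\sigma+\beta\tau$. Then
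$$\tr\gamma=2\alpha+2\delta\beta^2\kappa,\qquad (\tr\gamma)^2-4=4\delta\beta^2(1+2\alpha\kappa+\delta\beta^2\kappa^2).$$
\end{lemm}
\begin{proof}
Expanding the product gives $\tr\gamma=2\alpha^3+2\delta\alpha\beta^2(\sigma-1)+2\delta\beta^3\tau$. Both formulas now follow from $\alpha^2-\delta\beta^2=1$.
\end{proof}

\noindent Thus, if $\sigma$ and $\tau$ lie in $k$, then $\gamma$ has real trace for every $\lambda$ at once.

\subsection{A conic}

Given $x$ and $y$, the choice $z=-x$ has $\sigma=\tau=0$. We now deform this trivial solution. Consider the following elements of $k'$, which depend only on $x$ and $y$:
$$t=a+\bar a,\qquad d=(1-a^2)(1-\bar a^2),$$
$$r=1+a+\bar a-a^2-a\bar a-\bar a^2,\qquad e=\delta(r^2-2dt).$$
Assume $d\neq0$. Then $x$ and $y$ span a non-degenerate plane, so $z\mapsto(b,c,\tau)$ is a linear isomorphism from $D^0_{k'}$ onto $(F\otimes_kk')^3$. For $s,\tau\in k'$ we can therefore define $z(s,\tau)\in D^0_{k'}$ by the given value of $\tau$ and by
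\begin{equation}\label{eq-plane}
1+b=(1-a)(1+ts),\qquad 1+c=(1-\bar a^2)s.
\end{equation}
This is an affine function of $(s,\tau)$, and $z(0,0)=-x$.

\begin{prop}\label{prop-conic}
Let $x,y\in\mc{X}(k')$ with $d\neq0$. The triple $x,y,z(s,\tau)$ has $\sigma=rs\in k'$. The point $z(s,\tau)$ lies in $\mc{X}(k')$ if and only if
\begin{equation}\label{eq-conic}
\tau^2=es^2-2\delta ds.
\end{equation}
\end{prop}
\begin{proof}
From \eqref{eq-plane} we get
$$\sigma=(1-a)ts+(1-\bar a^2)s=rs,\qquad (1+a)(1+b)(1+c)=ds(1+ts).$$
The form $\tr(xyz)$ is alternating on trace zero elements. If $x,y,z$ are orthonormal, then $xyz$ is a scalar with square $-\delta^3$. It follows that for every triple with $x,y\in\mc{X}(k')$,
$$\tau^2=-\delta\det\Gram(x,y,z)=-\delta\big((z,z)(1-a^2)+2abc-b^2-c^2\big).$$
As $1-a^2$ is invertible, $(z,z)=1$ holds if and only if
$$\tau^2=-\delta(1+2abc-a^2-b^2-c^2)=\delta\big(\sigma^2-2(1+a)(1+b)(1+c)\big).$$
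The right-hand side equals $\delta(r^2s^2-2ds-2dts^2)=es^2-2\delta ds$.
\end{proof}

\noindent We parametrize the conic \eqref{eq-conic} by
$$\tau=\frac{-2\delta d\,\theta}{1-e\theta^2},\qquad s=\theta\tau,$$
where $\theta\in k'$ and $e\theta^2\neq1$. The corresponding point of $\mc{X}(k')$ has the form
\begin{equation}\label{eq-z}
z_\theta=-x+\frac{\theta}{1-e\theta^2}\,z'+\frac{\theta^2}{1-e\theta^2}\,z'',
\end{equation}
where $z',z''\in D^0_{k'}$ are regular functions of $(x,y)$ on the locus $d\neq0$.

\section{Local and global approximation}\label{sec-approx}

Let $v\notin S$ be a finite place of $k$, with residue characteristic $\ell$. By weak approximation, choose a non-zero $\delta\in\mc{O}_k$ which is a square in $k_v$, lies in $\delta_wk_w^{\times2}$ for $w\in S$, is positive in $k\subset\mb{R}$, and is negative at the other real places of $k$. Then $\delta$ is not a square at any place of $F$ where $D$ ramifies, so $F(\sqrt\delta)$ embeds in $D$. Fix $x_0\in\mc{X}(k)$ and a maximal order $\mc{O}$ containing it.

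\medskip

\noindent We first show that the conic contains $v$-integral points for suitable $y$ near $-x$, however far $x$ is from being integral.

\begin{lemm}\label{lemm-local}
Let $x\in\mc{X}(k_v)$. Let $W_x$ be the set of $y\in\mc{X}(k_v)$ such that $de\neq0$ and $z_\theta\in\mc{O}_v$ for some $\theta\in k_v$ with $e\theta^2\neq1$. Then $W_x$ is open, and $-x$ lies in its closure.
\end{lemm}
\begin{proof}
Openness follows from \eqref{eq-z}, because $\mc{O}_v$ is open. Write $\delta=\rho^2$ with $\rho\in k_v$, and identify $D_v$ with $M_2(F_v)$ so that $x=\diag(\rho,-\rho)$.

\medskip

The order $\mc{O}_v$ is the endomorphism ring of a lattice. This lattice has a basis whose first vector lies on the first coordinate axis, and the endomorphism with matrix $\diag(-\rho,\rho)$ in that basis belongs to $\mc{O}_v$. In the original basis it has the form
$$z_*=\rho\begin{pmatrix}-1&\xi_0\\0&1\end{pmatrix}.$$
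After a small change of $\xi_0$, we may assume that $\xi_0\in F_v^\times$ and still $z_*\in\mc{O}_v$.

\medskip

For small $\varepsilon\in k_v^\times$, let $a\in k_v$ be the square root of $1-\varepsilon^2$ close to $-1$, and put
$$y=\rho\begin{pmatrix}a&\varepsilon\xi_0\\ \varepsilon/\xi_0&-a\end{pmatrix}\in\mc{X}(k_v).$$
Then $(x,y)=a=\bar a$ and $d=\varepsilon^4$. As $\varepsilon\ra0$ we have $y\ra-x$, $t\ra-2$, $r\ra-4$ and $e\ra16\delta$. Take $s=-\varepsilon/8$. Equation \eqref{eq-conic} becomes $(\tau/s)^2=e+16\delta\varepsilon^3$. For small $\varepsilon$ it has a solution $\tau\in k_v$ with $\tau/s\ra4\rho$. Put $\theta=s/\tau$. Then $1-e\theta^2=-2\delta ds/\tau^2\neq0$, and $z_\theta=z(s,\tau)$.

\medskip

Write $z_\theta=\rho\left(\begin{smallmatrix}c&\xi\\ \xi'&-c\end{smallmatrix}\right)$. Multiplying the matrices gives
$$b-ac=\tfrac12(\varepsilon\xi_0\xi'+\varepsilon\xi/\xi_0),\qquad \tau/\rho=\tfrac12(\varepsilon\xi_0\xi'-\varepsilon\xi/\xi_0).$$
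By \eqref{eq-plane} we have $c=-1+\varepsilon^2s$ and $(b-ac)/s=(1-a)t-a\varepsilon^2\ra-4$. Therefore
$$\frac{\xi}{\xi_0}=\frac{b-ac-\tau/\rho}{-8s}\longrightarrow1.$$
Moreover $c\ra-1$ and $\xi'=(1-c^2)/\xi\ra0$. Thus $z_\theta\ra z_*$, and $y\in W_x$ for all small $\varepsilon$.
\end{proof}

\noindent We cannot expect a rational point of the conic to be integral everywhere. It will be enough to have integrality on a sparse set of places. Fix $j$ such that $\ell^{j-1}(\ell-1)>16[k:\mb{Q}]$, and put
$$\mc{B}=\{w\mid\ell\}\cup\{w:\ q_w^2\equiv1 \bmod \ell^j\}.$$
It is important that $\mc{B}$ does not depend on the conic.

\begin{lemm}\label{lemm-global}
Let $e\in k^\times$. Let $\Sigma$ be a finite set of finite places of $k$ outside which $2$, $\ell$ and $e$ are units. For $w\in\Sigma$ let $\theta_w\in k_w$ satisfy $e\theta_w^2\neq1$. Then there is $\theta\in k$, arbitrarily close to $\theta_w$ for each $w\in\Sigma$, such that $\theta/(1-e\theta^2)$ and $\theta^2/(1-e\theta^2)$ are integral at every $w\in\mc{B}\setminus\Sigma$.
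\end{lemm}
\begin{proof}
Let $M=k[Y]/(Y^2-e)$. We claim that there is $\zeta\in M^\times$ which is close to $1+\theta_wY$ at each $w\in\Sigma$, and is a unit at all places above $\mc{B}\setminus\Sigma$.

\medskip

It is enough to treat each field factor $M'$ of $M$. The Galois group of $M'(\mu_{\ell^j})/M'$ is a subgroup of $(\mb{Z}/\ell^j)^\times$ of order greater than $8$, and it has at most four elements of square one. By the Chebotarev density theorem, the primes of $M'$ not lying above $\mc{B}\cup\Sigma$ contain a set of density greater than $1/2$. They therefore generate every ray class group of $M'$ whose modulus is supported on the places above $\Sigma$.

Choose $\zeta_0\in M'^\times$ with the required behaviour above $\Sigma$. The part of its divisor prime to $\Sigma$ can be written as $(\zeta_1)\mf b$, where $\zeta_1$ is as close to $1$ above $\Sigma$ as we wish and $\mf b$ is prime to $\mc{B}\cup\Sigma$. The quotient $\zeta_0/\zeta_1$ proves the claim.

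\medskip

Write $\zeta=\theta_2+\theta_1Y$ and put $\theta=\theta_1/\theta_2$. At $w\in\mc{B}\setminus\Sigma$ the elements $\theta_1,\theta_2$ are integral, because $2e$ is a unit, and $\theta_2^2-e\theta_1^2$ is a unit. The two quantities in the statement are $\theta_1\theta_2$ and $\theta_1^2$ divided by this unit.
\end{proof}

\noindent We can now produce the relations that we need.

\begin{prop}\label{prop-rel}
Let $x\in\mc{X}(k)\cap\mc{O}[1/v]$ and $y\in\mc{X}(k)\cap W_x$. There is $z\in\mc{X}(k)$ with the following properties.
\begin{enumerate}
\item We have $z\in\mc{O}_w$ for all $w\in\mc{B}$.
\item For every $\lambda\neq\pm1$ of norm one in $\mc{O}_k[\sqrt\delta]$, the element $\gamma=\lambda(x)\lambda(y)\lambda(z)$ has trace in $k$, and $(\tr\gamma)^2-4\in\delta_wk_w^{\times2}$ for all $w\in S$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\Sigma$ as in Lemma \ref{lemm-global}, containing $S$ and all places $w$ at which $z'$ or $z''$ is not in $\mc{O}_w$. It contains $v$. Take for $\theta_v$ a parameter with $z_{\theta_v}\in\mc{O}_v$, and take $\theta_w=0$ at the other places of $\Sigma$. Let $\theta$ be a sufficiently good approximation given by the lemma, and put $z=z_\theta$.

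\medskip

At $v$ the point $z$ is close to $z_{\theta_v}\in\mc{O}_v$. At the other places of $\Sigma$ it is close to $-x\in\mc{O}_w$. At $w\in\mc{B}\setminus\Sigma$ it is integral by \eqref{eq-z}. This proves (1).

\medskip

By Proposition \ref{prop-conic}, both $\tau$ and $\sigma=r\theta\tau$ lie in $k$, and they are as small as we wish at the places of $S$. In Lemma \ref{lemm-trace} the coefficients $\alpha,\beta$ are integral and $\beta\neq0$. Hence $1+2\alpha\kappa+\delta\beta^2\kappa^2$ is a non-zero square in $k_w$ for all $w\in S$ and all $\lambda$. This proves (2).
\end{proof}

\section{Generation}\label{sec-gen}

This section is devoted to the following refinement of Theorem \ref{theo-a}.

\begin{theo}\label{theo-gen}
Let $\Gamma\subset D^1$ be an arithmetic subgroup. The special elements of $\Gamma$ generate a subgroup of finite index.
\end{theo}

\noindent Theorem \ref{theo-a} follows, because $\pi_1(X)$ has a subgroup of finite index which is the image of a torsion-free arithmetic subgroup of some $D^1$ (\cite{mr}, Chapter 8).

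\medskip

\noindent Let $\phi:\Gamma\ra Q$ be a homomorphism to an arbitrary group which kills every special element of $\Gamma$. Let $\mc{F}$ be the family of finite intersections of congruence subgroups and $D^1$-conjugates of $\Gamma$. If $\Gamma$ is a congruence subgroup, then so is every member of $\mc{F}$. Define $H_\phi$ to be the set of $g\in D^1$ for which there is $\Gamma'\in\mc{F}$, contained in $\Gamma\cap g^{-1}\Gamma g$, such that
$$\phi(ghg^{-1})=\phi(h)\qquad\text{for all }h\in\Gamma'.$$
This is a subgroup of $D^1$, and it is normalized by $\Gamma$.

\begin{prop}\label{prop-dense}
Let $v\notin S$, and let $\mc{O}$ be the order chosen in Section \ref{sec-approx}. Then $H_\phi\cap\mc{O}[1/v]^1$ is dense in $G_v$.
\end{prop}

\noindent There are three steps. We first choose a unit $\eta$. We then use Proposition \ref{prop-rel} to put suitable powers of the elements $\eta(x)$ into $H_\phi$. Finally we check that these powers generate a dense subgroup.

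\begin{proof}
Choose $\Gamma_0\in\mc{F}$ which is torsion-free, contained in $\Gamma$, and normal in $\mc{O}^1$. Exactly one real place of $k$ splits in $k(\sqrt\delta)$. By Dirichlet's theorem there is therefore a norm one unit $\eta\in\mc{O}_k[\sqrt\delta]$ of infinite order. If $\eta^n=\alpha+\beta\sqrt\delta$, then $(\tr\eta(x)^n)^2-4=4\delta\beta^2$. So $\eta(x)^n$ is special for all $x\in\mc{X}(k)$ and all $n\neq0$.

\begin{lemm}\label{lemm-unit}
After replacing $\eta$ by a positive power, the following hold.
\begin{enumerate}
\item If $z\in\mc{X}(k)$ lies in $\mc{O}_w$ for all $w\in\mc{B}$, then $\eta(z)^m\in\Gamma_0$ for some $m\geq1$ prime to $\ell$.
\item The closure of $\langle\eta\rangle$ in $(k(\sqrt\delta)\otimes_kk_v)^\times$ is a pro-$\ell$ group.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $w\notin\mc{B}$. Then $w\nmid\ell$, and the multiplicative groups of the residue fields of $k(\sqrt\delta)$ above $w$ have orders dividing $q_w^2-1$, which is not divisible by $\ell^j$. Hence the closure of $\langle\eta^{\ell^j}\rangle$ at $w$ has pro-order prime to $\ell$.

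The finitely many places at which $z$ is not integral lie outside $\mc{B}$. We can thus find $m$ prime to $\ell$ such that $\eta^{\ell^jm}$ is so close to $1$ at these places that $\eta(z)^{\ell^jm}\in\mc{O}^1$. Raising $\eta$ to the power $\ell^j[\mc{O}^1:\Gamma_0]$ gives (1). This property passes to further powers of $\eta$, and a further power satisfies (2).
\end{proof}

Now let $x\in\mc{X}(k)\cap\mc{O}[1/v]$ and put $g=\eta(x)\in\mc{O}[1/v]^1$. We claim that $g^{N'}\in H_\phi$ for some $N'\geq1$ prime to $\ell$.

\medskip

Some power of $g$ is integral at $v$, so $g^N\in\Gamma_0$ for some $N\geq1$. Write $N=\ell^iN'$ with $\ell\nmid N'$. The group
$$\Gamma_1=\bigcap_{n=0}^{N-1}g^n\Gamma_0g^{-n}$$
belongs to $\mc{F}$ and is normalized by $g$. Since $g^N$ is special, $\phi(g^N)=1$. For $h\in\Gamma_1$, the element $\phi(g^nhg^{-n})$ therefore depends only on $n$ modulo $N$.

\medskip

Suppose that $h\in\Gamma_1$ is such that $y=-hxh^{-1}$ lies in $W_x$. Then $\eta(y)=hg^{-1}h^{-1}$. Take $z$ as in Proposition \ref{prop-rel}, and then $m$ as in Lemma \ref{lemm-unit}. For every positive multiple $n$ of $m$, we have
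$$\eta(x)^n\eta(y)^n\eta(z)^n=(g^nhg^{-n}h^{-1})\cdot\eta(z)^n.$$
Both factors on the right lie in $\Gamma_0$, and the second is special. The left-hand side thus lies in the torsion-free group $\Gamma_0$, so by Proposition \ref{prop-rel}(2) it is special or trivial. Applying $\phi$ gives $\phi(g^nhg^{-n})=\phi(h)$. As $m$ is prime to $\ell$, we can choose $n\equiv N'\bmod N$. We obtain
\begin{equation}\label{eq-inv}
\phi(g^{N'}hg^{-N'})=\phi(h).
\end{equation}
Although $z$ and $m$ depend on $h$, the exponent $N'$ does not.

\medskip

The elements $h\in\Gamma_1$ satisfying \eqref{eq-inv} form a subgroup $\Gamma_2$. The closure $\overline{\Gamma}_1$ of $\Gamma_1$ in $G_v$ is open. The map $G_v\ra\mc{X}(k_v)$, $h\mapsto-hxh^{-1}$, is a submersion, hence open. By Lemma \ref{lemm-local}, the preimage of $W_x$ meets $\overline{\Gamma}_1$ in a non-empty open set. So $\Gamma_2$ contains a coset $h_0(\Gamma_1\cap U_v)$, with $h_0\in\Gamma_1$ and $U_v\subset G_v$ a compact open subgroup. It then contains $\Gamma_1\cap U_v$, which belongs to $\mc{F}$. This proves the claim.

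\medskip

By the claim and Lemma \ref{lemm-unit}(2), the closure of $H_\phi\cap\mc{O}[1/v]^1$ in $G_v$ contains $\eta(x)$ for every $x\in\mc{X}(k)\cap\mc{O}[1/v]$. In particular, it contains all conjugates of $\eta(x_0)$ under $\mc{O}[1/v]^1$, and hence under $G_v$. The group $G_v$ is a product of one or two groups $\SL_2(F_{\mf q})$, and $\eta(x_0)$ is non-central in each factor. Its conjugates therefore generate $G_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-gen}]
The special elements of $\Gamma$ generate a normal subgroup. Let $\phi:\Gamma\ra Q$ be the quotient map. We must show that $Q$ is finite. Fix $v\notin S$ and the corresponding order $\mc{O}$, and put
$$H=H_\phi\cap\mc{O}[1/v]^1,\qquad \Lambda=H\cdot(\Gamma\cap\mc{O}^1).$$
Then $\Lambda$ is a group in which $H$ is normal. Proposition \ref{prop-dense} shows that $H$ is infinite and that $\mc{O}[1/v]^1=H\cdot\mc{O}^1$. So $\Lambda$ has finite index in $\mc{O}[1/v]^1$. By the normal subgroup theorem, $H$ has finite index in $\mc{O}[1/v]^1$ as well.

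\medskip

It follows that $H\cap\Gamma$ has finite index in $\Gamma$, and so is finitely generated. By the definition of $H_\phi$, the image under $\phi$ of each generator centralizes a subgroup of finite index in $Q$. Intersecting these subgroups with $\phi(H\cap\Gamma)$, we see that the finitely generated group $Q$ is virtually abelian.

\medskip

Suppose that $Q$ is infinite. Then some torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index has a non-zero homomorphism $c:\Gamma'\ra\mb{Z}$ which factors through $\phi$. Let $\omega$ be the pullback to $\mb{H}^3$ of the harmonic $1$-form representing $c$. For $g\in H$, the forms $g^*\omega$ and $\omega$ descend to a common finite cover of $\Gamma'\backslash\mb{H}^3$ on which they have the same periods. Both are harmonic, so $g^*\omega=\omega$. But $H$ is dense in the connected group $\SL_2(\mb{C})$, and $\mb{H}^3$ has no non-zero invariant $1$-form. This contradiction completes the proof.
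\end{proof}

\noindent The index can be greater than one. Suppose that $D$ is ramified at a prime $\mf p\neq\bar{\mf p}$ of norm $q$. Let $\mc{O}$ be a maximal order and let $\Gamma\subset\mc{O}^1$ be the principal congruence subgroup of level $\bar{\mf p}$. Reduction at $\mf p$ maps $\Gamma$ onto the group of norm one elements of $\mb{F}_{q^2}$. An element of $\Gamma$ with trace in $k$ has trace $2$ modulo $\bar{\mf p}$, hence also modulo $\mf p$, so its image is trivial. The index is thus divisible by $q+1$.

\section{Torsion homology}\label{sec-torsion}

We now show that the homology missed by special elements is always Eisenstein. Let $\Gamma=D^1\cap U$, where $U$ is a compact open subgroup of the finite adelic points of $D^1$. Call a prime $\mf q$ of $F$ \emph{good} if it does not lie above $S$, has norm $N\mf q>3$, and satisfies $U=U^{\mf q}\times\SL_2(\mc{O}_{F,\mf q})$ for some identification of $D_{\mf q}$ with $M_2(F_{\mf q})$. Almost all primes are good.

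\medskip

\noindent For good $\mf q$, choose by strong approximation an element
$$g\in D^1\cap U\diag(\varpi_{\mf q},\varpi_{\mf q}^{-1})U.$$
Let $A$ be an abelian group and let $c\in H^1(\Gamma,A)=\Hom(\Gamma,A)$. We write $c^g$ for the homomorphism $h\mapsto c(ghg^{-1})$ on $\Gamma\cap g^{-1}\Gamma g$. Then $T_{\mf q}c$ is the corestriction of $c^g$ to $\Gamma$. The degree of $T_{\mf q}$ is $[\Gamma:\Gamma\cap g^{-1}\Gamma g]=N\mf q^2+N\mf q$.

\begin{theo}\label{theo-eis}
Suppose that $c\in H^1(\Gamma,A)$ vanishes on all special elements of $\Gamma$. Then for every good prime $\mf q$,
$$(T_{\mf q}-\deg T_{\mf q})^2c=0.$$
\end{theo}
\begin{proof}
As $A$ is abelian, the group $H_c$ of Section \ref{sec-gen} contains $\Gamma$. Its adelic closure $\overline{H}_c$ is therefore an open subgroup containing $U$, and $H_c=D^1\cap\overline{H}_c$. Let $v$ be the place of $k$ below $\mf q$. The open subgroup $\overline{H}_c\cap G_v$ of $G_v$ is normalized by $H_c$, which is dense in $G_v$ by Proposition \ref{prop-dense}. It is thus normal, and so equals $G_v$. Since $g\in UG_vU$, we get $g\in H_c$.

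\medskip

This says that $c^g-c$ vanishes on a congruence subgroup, which we may take to be normal in $\Gamma$. Its corestriction
$$c'=(T_{\mf q}-\deg T_{\mf q})c$$
vanishes on the same subgroup. Hence $c'$ extends to a locally constant homomorphism $U\ra A$. This homomorphism factors through $U^{\mf q}$, because $\SL_2(\mc{O}_{F,\mf q})$ is perfect when $N\mf q>3$. The component of $g$ away from $\mf q$ lies in $U^{\mf q}$, so $(c')^g=c'$ on $\Gamma\cap g^{-1}\Gamma g$. Therefore $T_{\mf q}c'=(\deg T_{\mf q})c'$.
\end{proof}

\noindent Take $A=\mb{Q}/\mb{Z}$ and combine this with Theorem \ref{theo-gen}. We find that the special elements span a subgroup of finite index in $H_1(\Gamma,\mb{Z})$, and that this subgroup contains the image of $(T_{\mf q}-\deg T_{\mf q})^2$ for every good $\mf q$. In particular, they span the localization of $H_1(\Gamma,\mb{Z})$, torsion included, at every non-Eisenstein maximal ideal of the Hecke algebra.

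\begin{proof}[Proof of Theorem \ref{theo-b}]
Here $k=\mb{Q}$. Let $S$ consist of the primes below the ramification of $D$ together with the primes that are required to split, and take $\delta_w=1$ for the latter. Since $c$ is not Eisenstein, Theorem \ref{theo-eis} gives a special element $\gamma\in\Gamma$ with $c(\gamma)\neq0$. Its trace is a rational integer of absolute value greater than $2$. So $K=\mb{Q}(\sqrt{(\tr\gamma)^2-4})$ is a real quadratic field, the prescribed primes split in it, and $F(\gamma)=FK$.
\end{proof}

\end{document}
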